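\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{thm*}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Psm}{\mathbb P_{\mathrm{sm}}}
\newcommand{\KK}{\mathbb K}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Dimers on the triangular lattice]{Uniqueness and spectral gap for dimers on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random dimer coverings of a bipartite planar lattice feel the boundary of their domain at macroscopic distances. On the triangular lattice, exact computations in the full plane suggest that there is instead a single smooth phase. We prove this for arbitrary domains and arbitrary positive weights in the three lattice directions: the influence of the boundary decays exponentially in total variation. In particular, the Gibbs measure is unique. We deduce that the dynamics which switches alternating cycles of length at most eight, or equivalently the Rokhsar--Kivelson Hamiltonian with these ring exchanges, has a spectral gap that is uniform in the size of the system.
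\end{abstract}

\maketitle

\section{Introduction}

A random dimer covering of a large piece of a bipartite planar lattice depends strongly on the shape of that piece. The domain can split into frozen, rough and smooth regions, and there is a two-parameter family of Gibbs measures~\cite{CKP,KOS}. For lozenge tilings, one knows which of these measures appears at a rough point of a general domain~\cite{Agg}, and the local dynamics has been analyzed on the hexagon~\cite{AT}. Quantum dimer models inherit this sensitivity to the boundary~\cite{SSSG}. The whole theory rests on the height function, which does not exist unless the lattice is bipartite.

The basic non-bipartite example is the triangular lattice. Moessner and Sondhi~\cite{MS} predicted that on this lattice the quantum dimer model of Rokhsar and Kivelson~\cite{RK} has a gapped liquid phase with deconfined monomers, which includes the point where the ground state is given by the classical dimer measure. The full-plane dimer correlations were computed in~\cite{FMS,IIF} and decay exponentially. The full-plane correlation of two monomers separated along a lattice row has a positive limit~\cite{BE,BB}. The gap has been measured numerically~\cite{Iva}, while the rigorous work on the corresponding classical dynamics concerns its irreducibility~\cite{KR,HLT}.

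To our knowledge, two questions have remained open. Can a boundary condition produce a Gibbs measure other than the one in these computations? Does a local dynamics have a uniform spectral gap? Uniqueness is known when monomers are allowed with positive activity~\cite{vdB}, but that argument does not reach dimer coverings. There is no monotonicity to exploit. Nor is it enough that the full-plane inverse Kasteleyn matrix decays exponentially, since the same is true for the weights of the two-periodic Aztec diamond.

Our starting point is the smooth coupling of Beffara, Chhita and Johansson~\cite[Sections 4.2 and 7]{BCJ}. They write the inverse Kasteleyn matrix of the two-periodic Aztec diamond as that of the full-plane smooth phase plus a small correction. They then expand in the correction and sum the remaining minors over disjoint events, which turns a bound on matrix entries into a bound in total variation. We use a Pfaffian form of this argument to answer both questions. It needs two new inputs. The minors are now controlled by correlations of arbitrarily many monomers, which we have to bound. More seriously, the correction is given in~\cite{BCJ} by an exact formula, and no such formula exists for a general domain. We bound it by first removing an optimal set of vertices from the domain, and then showing that they can be put back at small cost.

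\subsection{The dimer model}
We realize the triangular lattice on the vertex set $\Z^2$, with edges in the directions $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(1,1)$. An edge $e$ in direction $e_i$ has weight $t(e)=t_i$, where $t_1,t_2,t_3>0$ are fixed. For a set $\omega$ of edges, $t(\omega)$ is the product of their weights and $v(\omega)$ is the set of their endpoints. The constants $C,c>0$ depend only on the weights and may change from line to line.

A \emph{dimer covering} of $D\subset\Z^2$ is a set $M$ of disjoint edges with $v(M)=D$. For finite $D$, let $Z(D)=\sum_M t(M)$ and, if $Z(D)>0$, let $\PP_D(M)=t(M)/Z(D)$. When we consider coverings of $D\setminus S$, we call the points of $S$ \emph{monomers}.

We write $|x|$ for the supremum norm, $B_n(z)=\{x\in\Z^2:|x-z|\le n\}$ and $B_n=B_n(0)$. A \emph{rectangle} $R$ is a product of two integer intervals, and $R^\circ$ is $R$ without its extreme rows and columns. A \emph{boundary condition} for $R$ is a set $D$ with $R^\circ\subset D\subset R$ and $Z(D)>0$. A measure on dimer coverings of $\Z^2$ is a \emph{Gibbs measure} if, for every $R$ and given the edges not contained in $R$, the remaining dimers have law $\PP_D$, where $D$ is the set of vertices left uncovered.

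\subsection{Local dynamics}
For a cycle $\gamma$ of even length, let $\Pi_\gamma$ be the conditional expectation given all edges not on $\gamma$. It resamples between the two coverings of $\gamma$ if $\gamma$ is alternating, and does nothing otherwise. On $L^2(\PP_D)$, set
\[
H_D=\sum_{\gamma\subset D,\ |\gamma|\le 8}(I-\Pi_\gamma).
\]
Then $-H_D$ generates the dynamics in which each cycle of length at most eight is resampled at rate one. After conjugation by $\sqrt{\PP_D}$, the operator $H_D$ is the Rokhsar--Kivelson Hamiltonian with these ring exchanges. The same definitions apply in the plane and on a torus. The number eight comes from a theorem of Kenyon and R\'emila~\cite{KR}, see also~\cite{HLT}: this dynamics is irreducible whenever the finite graph induced by $D$ has no holes.

\subsection{Informal Statement of Theorem}

\begin{thm*}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:gap}]
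At distance $n$ from the boundary of any domain, a random dimer covering agrees with a sample of one fixed Gibbs measure, except with probability exponentially small in $n$. The spectral gap of $H$ is bounded below uniformly on squares with arbitrary boundary conditions, on tori and in the plane.
\end{thm*}

\begin{remark}
\begin{enumerate}
\item For $t_3=0$ we have domino tilings, and the theorem fails. Thus diagonal edges of any fixed positive weight destroy the arctic circle.
\item The Hamiltonian of~\cite{MS} uses only cycles of length four. That dynamics has frozen configurations, and we do not prove a gap for it.
\item The theorem of Kenyon and R\'emila is used only for the number eight. Without it, our proof gives the gap with a larger fixed bound on the length of the cycles.
\end{enumerate}
\end{remark}

\section{Combinatorial definitions}\label{sec:comb}

On a bipartite lattice, a covering can be so rigid that no local change is possible. We show here that on the triangular lattice monomers can always be moved, created and annihilated locally.

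\begin{defi}
A finite set $U$ is a \emph{block} if, after a translation, $U\subset\Z\times[0,m+1]$ for some $m\ge3$, and
\begin{enumerate}
\item for $1\le j\le m$, row $j$ of $U$ is an interval containing $[1,8]$;
\item each vertex of $U$ in row $0$ has a neighbor in row $1$ of $U$, and each vertex of $U$ in row $m+1$ has a neighbor in row $m$ of $U$.
\end{enumerate}
If rows $1,\dots,m$ contain $[-8,8]$, we call $\{0\}\times[1,m]$ a \emph{spine} of $U$.
\end{defi}

\begin{lemma}\label{lem:block}
A block $U$ with $|U|$ even has a dimer covering. So does $U\setminus X$, if $X$ is a proper subset of a spine of a block $U$ and $|U\setminus X|$ is even.
\end{lemma}

\begin{proof}
Match adjacent vertices of row $0$ until no two of the remaining ones are adjacent. A remaining vertex $(i,0)$ is adjacent to $(i,1)$ and $(i+1,1)$. Insert it into row $1$ between these two, or at the end of the row if only one of them is in $U$. Treat row $m+1$ in the same way. It remains to cover paths $P_1,\dots,P_m$, whose vertices we number from the left. Among any three consecutive vertices of row $j$, both parities of position in $P_j$ occur.

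For every $j$ such that $|P_1|+\dots+|P_j|$ is odd, we select one edge between rows $j$ and $j+1$. We take it in columns $1$ to $4$ if $j$ is odd, and in columns $5$ to $8$ if $j$ is even. We require that the first selected vertex of each path has odd position and that the second, if there is one, has even position. This can be arranged, because at most one of the two rows has insertions. Choose the endpoint in that row first, and then choose between its two neighbors in the other row, which have opposite parities. The selected vertices cut the paths into segments of even length, and these have dimer coverings.

For the second statement, split $U\setminus X$ into the part to the left of the spine and the part to the right. Put $(0,m+1)$ in the left part and $(0,0)$ in the right part, if they are present. Distribute the remaining vertices of the spine so that both parts are even. Both parts are blocks.
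\end{proof}

A map between sets of coverings that acts only in a given region of bounded size is boundedly many-to-one and changes weights by a bounded factor. This gives the following comparisons.

\begin{lemma}\label{lem:surgery}
Let $S\subset D$.
\begin{enumerate}
\item[(i)] Suppose that $B_8(z)\subset D$. Let $S'=S\setminus B_8(z)$ if $|S\cap B_8(z)|$ is even, and $S'=(S\setminus B_8(z))\cup\{z\}$ otherwise. Then $Z(D\setminus S)\le CZ(D\setminus S')$.
\item[(ii)] If $k\geq 1$ and $B_{k+8}(u)\subset D$, then, with $C_k$ also depending on $k$,
\[
C_k^{-1}Z(D)\le Z(D\setminus\{u,u+ke_2\})\le C_kZ(D).
\]
\item[(iii)] Let $n\ge40$ and $A=B_{n+1}\setminus B_{n/2}$, and suppose that $B_8(z)\subset D$ for all $z\in A$. If the points of $S$ can be joined in pairs by paths in $A$ of total length $m$, then $Z(D\setminus S)\le C^mZ(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), remove the dimers meeting $B_8(z)$. Their endpoints together with $B_8(z)$ form a block with a spine through $z$, and Lemma~\ref{lem:block} applies. The same argument in $B_{k+8}(u)$ gives (ii).

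For (iii), apply (i) with $z$ the vertex following a monomer on its path. If this monomer is alone in $B_8(z)$, then $m$ decreases by one. If $B_8(z)$ contains $k\ge2$ monomers, then $m$ increases by at most $16k$ and $|S|$ decreases by at least $2k/3$. In both cases $m+32|S|$ decreases. Initially it is at most $65m$.
\end{proof}

In particular, (i) moves a monomer at a bounded cost per step until it comes close to another one, and then the number of monomers drops.

\section{Main Theorems}

For a finite set $\Lambda$, let $d_\Lambda(\PP,\PP')$ be the total variation distance between the laws of the set of dimers meeting $\Lambda$ under $\PP$ and $\PP'$.

\begin{thm}\label{thm:main}
There is a unique Gibbs measure $\Psm$. For every $n$ and every finite $D\supset B_n$ with $Z(D)>0$,
\begin{equation}\label{eq:main}
d_{B_{n/2}}(\PP_D,\Psm)\le Ce^{-cn}.
\end{equation}
Moreover, there is a constant $\rho_\infty>0$ such that, if $n\ge C$ and $x,y\in B_{n/2}$ are distinct, then
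\begin{equation}\label{eq:deconf}
\left|\frac{Z(D\setminus\{x,y\})}{Z(D)}-\rho_\infty\right|\le Ce^{-c|x-y|}.
\end{equation}
\end{thm}

Call a rectangle \emph{fat} if neither side is more than three times as long as the other.

\begin{thm}\label{thm:gap}
There is $g>0$, depending only on the weights, with the following properties.
\begin{enumerate}
\item For every boundary condition $D$ for a fat rectangle and every $f\in L^2(\PP_D)$, we have $g\Var(f)\le\langle f,H_Df\rangle$.
\item The same inequality holds for local functions in $L^2(\Psm)$.
\item On the torus $(\Z/N\Z)^2$, with $N>8$ even, $H$ has no eigenvalue in $(0,g)$.
\end{enumerate}
\end{thm}

We expect that the mixing time on a square of side $n$ is of order $\log n$, and that the second statement remains true with cycles of length four only.

The proofs rest on four propositions, which we state in Section~\ref{sec:aux}. The two theorems are deduced from them in Section~\ref{sec:proof}. Section~\ref{sec:plane} proves the first two propositions, which concern monomers in the full plane. Section~\ref{sec:couple} proves the third, which is the coupling. Section~\ref{sec:boundary} proves the last one, which controls an arbitrary boundary.

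\section{Auxiliary Results}\label{sec:aux}

\subsection{The Kasteleyn matrix and its inverse}
Let $U\subset\Z^2$ be finite or cofinite. A \emph{Kasteleyn matrix} $K_U$ is a real antisymmetric matrix on $U$, with $|K_U(x,y)|=t(xy)$ on edges and zero elsewhere, that obeys the following rule. The product of its signs counterclockwise around a simple cycle is $(-1)^{p+1}$, where $p$ is the number of vertices of $U$ strictly inside the cycle.

For $U=\Z^2$ this is Kasteleyn's orientation~\cite{Kas}. To delete a vertex, one reverses the signs along a dual path from an adjacent face to infinity. The matrix $K_U$ is unique up to \emph{gauge}, that is, conjugation by a diagonal matrix of signs. Consequently, if two sets agree in a rectangle, their Kasteleyn matrices can be chosen to agree there. We always make this choice.

Write $G_U=K_U^{-1}$. For finite $D$, Kasteleyn's theorem says that $|\Pf K_D|=Z(D)$. If $Z(D)>0$ and $I\subset D$ is even, the formula for Pfaffian minors of an inverse gives
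\begin{equation}\label{eq:minor}
|\Pf G_D[I]|=\frac{|\Pf K_D[D\setminus I]|}{Z(D)}\le\frac{Z(D\setminus I)}{Z(D)}.
\end{equation}
Equality holds if each cycle in $D\setminus I$ encloses an even number of points of $I$. We use two cases of equality. First, for a set $\omega$ of disjoint edges,
\begin{equation}\label{eq:local}
\PP_D(\omega\subset M)=t(\omega)\,|\Pf G_D[v(\omega)]|.
\end{equation}
Second, suppose that $u\notin D$, that all neighbors of $u$ are in $D$, and that $u'$ is one of them. Summing over the partner of $u$ gives
\begin{equation}\label{eq:move}
\frac{Z((D\cup\{u\})\setminus\{u'\})}{Z(D)}=\sum_{x\sim u}t(ux)\,|G_D(x,u')|.
\end{equation}

For finite $T$, write $\KK_T$ and $\GG_T$ for $K_U$ and $G_U$ with $U=\Z^2\setminus T$.

\begin{prop}\label{prop:invert}
There are $\ell_0\in\mathbb N$ and $\kappa>0$ such that the following holds. Call a finite set $T$ \emph{sparse} if its points are at mutual distance at least $\ell_0$. For sparse $T$, the operator $\KK_T$ is invertible on $\ell^2$, with $\|\GG_T\|\le C$ and $|\GG_T(x,y)|\le Ce^{-2\kappa|x-y|}$.
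\end{prop}

For a rectangle $R$, let $\partial R$ be the set of endpoints of the edges leaving $R$, and let $d_R(x)$ be the distance from $x$ to $\Z^2\setminus R$. The following resolvent estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:resolvent}
Let $T$ be sparse. Suppose that $U\cap R=R\setminus T$ and that $K_U$ is invertible. Then for $x,y\in R\setminus T$,
\[
|G_U(x,y)-\GG_T(x,y)|\le C\Big(1+\max_{p,q\in U\cap\partial R}|G_U(p,q)|\Big)e^{-\kappa(d_R(x)+d_R(y))}.
\]
\end{lemma}

From now on $T_0$ is either $\emptyset$ or $\{0\}$. We say that a finite set $D$ \emph{fills} $(R,T_0)$ if $Z(D)>0$ and $D\cap R=R\setminus T_0$. In this case we define the correction $F_D$ on $R\setminus T_0$ by
\[
G_D=\GG_{T_0}+F_D,
\]
and we write $\|F_D\|_\Lambda=\sum_{x,y\in\Lambda\setminus T_0}|F_D(x,y)|$ for $\Lambda\subset R$.

\subsection{Monomers in the full plane}

\begin{prop}\label{prop:monomers}
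Fix $T_0$. There are numbers $\rho(T)$, indexed by the even sets $T$ disjoint from $T_0$ with $T\cup T_0$ sparse, such that the following hold.
\begin{enumerate}
\item[(i)] If $D$ fills $(B_k,T_0)$, $T\subset B_{k-1}$ and $\|F_D\|_{B_k}\le c$, then
\[
\frac{Z(D\setminus T)}{Z(D)}=\rho(T)\big(1+O(\|F_D\|_{B_k})\big).
\]
\item[(ii)] For each neighbor $e$ of $0$, we have $\sum_{x\sim0}t(0x)|\GG_{\{0\}}(x,e)|=1$.
\item[(iii)] $C^{-|T|}\le\rho(T)\le C^{|T|}$.
\item[(iv)] For $T_0=\emptyset$, there is $\rho_\infty>0$ with $|\rho(\{x,y\})-\rho_\infty|\le Ce^{-c|x-y|}$.
\end{enumerate}
\end{prop}

\subsection{Smooth coupling}
The next statement is our version of the coupling in~\cite{BCJ}. Let $\Lambda^+$ be $\Lambda$ together with its neighbors.

\begin{prop}\label{prop:couple}
There is a Gibbs measure $\Psm$ given by~\eqref{eq:local} with $\GG_\emptyset$ in place of $G_D$. If $D$ fills $(R,\emptyset)$ and $\Lambda^+\subset R$, then
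\[
d_\Lambda(\PP_D,\Psm)\le\exp\big(C\|F_D\|_{\Lambda^+}\big)-1.
\]
\end{prop}

\subsection{Control of the boundary}

\begin{prop}\label{prop:boundary}
If $n\ge C$ and $D$ fills $(B_n,T_0)$, then $\|F_D\|_{B_{2n/3}}\le e^{-cn}$.
\end{prop}

Nothing is assumed here about $D$ outside $B_n$, except that $Z(D)>0$.

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:gap}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:couple} and~\ref{prop:boundary} give~\eqref{eq:main}. Under any Gibbs measure, the law of the dimers meeting $B_{n/2}$ is an average of their laws under measures $\PP_D$ with $D\supset B_n$. Letting $n\to\infty$ proves uniqueness. For $|x-y|\ge\ell_0$, the bound~\eqref{eq:deconf} follows from Proposition~\ref{prop:boundary} and Proposition~\ref{prop:monomers}(i),(iv), since $|x-y|\le n$. For $|x-y|<\ell_0$ it follows from Lemma~\ref{lem:surgery}(i).
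\end{proof}

For the gap we must also show that information does not travel along the boundary of a rectangle. The principle that a one-dimensional boundary cannot carry information is due to Martinelli, Olivieri and Schonmann~\cite{MOS}. Dimers have hard constraints, including a parity constraint on every cut, so we give a direct argument in two lemmas. In both, $w$ is larger than a sufficiently large constant.

\begin{lemma}\label{lem:rect}
Let $R$ be a rectangle with sides in $[w/2,w^3]$, and let $D\supset R$ be finite. If $x\neq y$ and $d_R(x),d_R(y)\ge9$, then $Z(D\setminus\{x,y\})\le CZ(D)$. If $Z(D)>0$ and $d_R(x),d_R(y)\ge10$, then
\begin{equation}\label{eq:Frect}
|F_D(x,y)|\le Ce^{-\kappa(d_R(x)+d_R(y))}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Z(D\setminus\{x,y\})>0$. Choose a self-avoiding path $x=x_0,x_1,\dots$ to $y$ in $\{d_R\ge9\}$, of length at most $Cw^3$, on which $d_R$ takes each value below $w/5$ at most $C$ times. Put $d_i=\min(d_R(x_i),|x_i-y|)$. Then $\sum_ie^{-cd_i}\le C$.

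We move the monomer $x$ along this path. If $d_i\geq C$, then~\eqref{eq:move}, Proposition~\ref{prop:boundary} centered at the monomer $x_i$, and Proposition~\ref{prop:monomers}(ii) give
\[
Z(D\setminus\{x_i,y\})\le(1+Ce^{-cd_i})\,Z(D\setminus\{x_{i+1},y\}).
\]
For the boundedly many other steps we use Lemma~\ref{lem:surgery}(i), which finally removes both monomers. This proves the first claim. The second follows from~\eqref{eq:minor} and Lemma~\ref{lem:resolvent}, applied to the rectangle $\{d_R\ge10\}$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $R=[-\alpha,\beta]\times[0,h+1]$ with $\alpha,\beta,h\in[w,w^2]$. Let $D$ and $D'$ be boundary conditions for $R$ that differ only in the rightmost column. Let $\tau$ be the set of dimers joining column $0$ to column $1$. The laws of $\tau$ under $\PP_D$ and $\PP_{D'}$ are at total variation distance at most $1-c$.
\end{lemma}

\begin{proof}
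Let $\Lambda=\{0\}\times[k+1,h-k]$, and let $\tau_0$ consist of the dimers of $\tau$ meeting $\Lambda$. By~\eqref{eq:Frect} for $R^\circ$,
\[
\|F_D\|_{\Lambda^+}\le C\big(e^{-\kappa k}+w^2e^{-\kappa w}\big)^2,
\]
and likewise for $D'$. By Proposition~\ref{prop:couple}, we can fix a constant $k\ge40$ such that the two laws of $\tau_0$ are at distance at most $1/2$.

The number $|\tau|$ has the parity of the number of vertices in the columns up to $0$, which is the same for $D$ and $D'$. Let $\tau^*$ be $\tau_0$, with the edge from $(0,2)$ to $(1,2)$ added if this is needed for the right parity. It suffices to prove that
\begin{equation}\label{eq:cut}
\PP_D(\tau)\le C\,\PP_D(\tau^*)
\end{equation}
for every value of $\tau$, and the same for $D'$. Indeed, only boundedly many values of $\tau$ share a given $\tau_0$, so $\PP_D(\tau^*)\ge c\,\PP_D(\tau_0)$. The two laws of $\tau$ then have a common part of mass at least $c/2$.

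Let $D_-(\tau)$ and $D_+(\tau)$ be the parts of $D\setminus v(\tau)$ on the two sides of the cut. Then $\PP_D(\tau)=t(\tau)Z(D_-(\tau))Z(D_+(\tau))/Z(D)$. Take a covering of $D_-(\tau)$ and remove the dimers meeting $[-40,0]\times[1,k]$ or $[-40,0]\times[h-k+1,h]$. The vertices of $D_-(\tau^*)$ that are now uncovered form two blocks of equal parity, each with a spine in column $-20$. By Lemma~\ref{lem:block} we can cover them, leaving out $x=(-20,20)$ and $y=(-20,h-20)$ if they are odd. Hence
\[
Z(D_-(\tau))\le CZ(D_-(\tau^*))+CZ(D_-(\tau^*)\setminus\{x,y\})\le CZ(D_-(\tau^*)),
\]
where the last step is Lemma~\ref{lem:rect}. The same argument in columns $1$ to $41$ applies to $D_+$, and~\eqref{eq:cut} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We use the bisection method of~\cite{BCC}. For a fat rectangle $R$, let $\lambda(R)$ be the least constant such that $\Var(f)\le\lambda(R)\langle f,H_Df\rangle$ for all boundary conditions $D$ and all $f$. These sets have no holes, so $\lambda(R)<\infty$ by~\cite{KR}.

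By symmetry, suppose that the longer side of $R$ consists of the columns $1,\dots,a$, with $a$ large. Choose $s=\lfloor a^{1/4}\rfloor$ disjoint intervals in $[0.4a,0.6a]$, each of length at least $a^{3/4}/6$. For one such interval $[p,q]$, let $R_1$ consist of the columns up to $q$, and $R_2$ of the columns from $p$ on. Both are fat, and both have at most two thirds of the area of $R$. Let $P_i$ be the conditional expectation under $\PP_D$ given the edges not contained in $R_i$, and let $E$ be the expectation.

Put $w=\lceil\sqrt a\rceil$ and place vertical cuts at spacing $w$, starting at the right side of $R_1$ and moving left through $R_1\cap R_2$. The sets of dimers crossing these cuts form a Markov chain with at least $ca^{1/4}$ steps. By Lemma~\ref{lem:cut}, each step contracts total variation by a factor $1-c$. Therefore $P_1P_2-E$ has norm at most $2e^{-ca^{1/4}}$ on $L^\infty$. Its norm on $L^1$ is at most $2$, so its norm on $L^2$ is at most $\eps=2e^{-ca^{1/4}/2}$.

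Two orthogonal projections satisfy $\|P_1+P_2\|\le1+\|P_1P_2\|$. Applying this on functions of mean zero, we get
\[
(1-\eps)\Var(f)\le\sum_{i=1}^2\langle f,(I-P_i)f\rangle\le\max_i\lambda(R_i)\,\langle f,(H_D+H_{R_1\cap R_2})f\rangle,
\]
where $H_{R_1\cap R_2}$ contains the terms of $H_D$ with $\gamma\subset R_1\cap R_2$. Averaging over the $s$ intervals gives
\[
\lambda(R)\le(1+Ca^{-1/4})\max_{R'}\lambda(R'),
\]
with the maximum over fat rectangles of at most two thirds the area of $R$. Iterate until $a$ is below a constant. The areas decrease geometrically, so the product of the factors is bounded. This proves (1). Statement (2) follows by conditioning on the edges not contained in $B_n$ and letting $n\to\infty$ in~\eqref{eq:main}.

For (3) we use Knabe's argument~\cite{Kna}. Put $Q_\gamma=I-\Pi_\gamma$. Let $R$ run over the $m\times m$ squares in the torus, where $N>2m$, and let $H_R$ contain the terms of $H$ with $\gamma\subset R$. By (1), $H_R^2\ge gH_R$. If $n(\gamma,\gamma')\le m^2$ is the number of squares containing both $\gamma$ and $\gamma'$, then
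\[
m^2H^2-\sum_RH_R^2=\sum_{\gamma,\gamma'}\big(m^2-n(\gamma,\gamma')\big)Q_\gamma Q_{\gamma'}\ge-CmH.
\]
Indeed, for disjoint cycles the projections commute, so their product is nonnegative. For intersecting cycles the coefficient is at most $Cm$, and $Q_\gamma Q_{\gamma'}+Q_{\gamma'}Q_\gamma\ge-Q_\gamma-Q_{\gamma'}$. Since $\sum_RH_R\ge(m^2-Cm)H$, we obtain $H^2\ge(g-C/m)H$. Fix $m$ large and decrease $g$, also to account for the finitely many $N\le2m$.
\end{proof}

\section{Proofs of Proposition~\ref{prop:invert} and Proposition~\ref{prop:monomers}}\label{sec:plane}

\subsection{Invertibility}
We need two standard facts, whose proofs are recalled in Appendix~\ref{app}. The second is the Combes--Thomas estimate~\cite{CT}.

\begin{lemma}\label{lem:standard}
For $b>0$ there are $r(b),\kappa(b)>0$ such that, for every finite $T$, the following hold.
\begin{enumerate}
\item[(i)] Let $Y\subset\Z^2\setminus T$. If $\|\KK_T\psi\|\ge b\|\psi\|$ whenever $\psi$ is supported in a set $Y\cap B_{r(b)}(z)$, then $\|\KK_T\psi\|\ge\frac b2\|\psi\|$ for all $\psi\in\ell^2(Y)$.
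\item[(ii)] If $\|\KK_T\psi\|\ge b\|\psi\|$ for all $\psi$, then $\KK_T$ is invertible and $|\GG_T(x,y)|\le\frac2be^{-2\kappa(b)|x-y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:invert}]
\emph{No monomer.} Define orthogonal operators by $(\mathsf S_i\psi)(x)=\sgn\KK_\emptyset(x,x+e_i)\,\psi(x+e_i)$, so that $\KK_\emptyset=\sum_it_i(\mathsf S_i-\mathsf S_i^{-1})$. Unit rhombi and triangles of side two have no interior vertices, so the sign rule gives
\[
\mathsf S_i\mathsf S_j=-\mathsf S_j\mathsf S_i\quad(i\ne j),\qquad\mathsf S_1^2\mathsf S_2^2\mathsf S_3^{-2}=-I.
\]
The first relation shows that $\|\KK_\emptyset\psi\|^2=\sum_it_i^2\|\mathsf S_i^2\psi-\psi\|^2$. The second shows that $2\|\psi\|\le\sum_i\|\mathsf S_i^2\psi-\psi\|$. Hence $\KK_\emptyset$ is bounded below.

\emph{One monomer.} On a box away from the origin, $\KK_{\{0\}}$ is gauge equivalent to $\KK_\emptyset$. By Lemma~\ref{lem:standard}(i) it is bounded below on functions vanishing on some box $B_r$, and so
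\[
\|\psi\|\le C\|\KK_{\{0\}}\psi\|+C\|\psi1_{B_r}\|
\]
for all $\psi$. If $\KK_{\{0\}}$ is not bounded below, a weak limit of unit vectors therefore gives $\psi\in\ell^2$ with $\KK_{\{0\}}\psi=0$ and $\psi(x)\ne0$ for some $x$.

We exclude this using a torus of odd side, in the spirit of Lieb, Schultz and Mattis~\cite{LSM}. Let $\ell$ be large and let $\mathcal T=(\Z/N\Z)^2$ with $N>3\ell$ odd. The number $Z_1=Z(\mathcal T\setminus\{y\})$ is positive and, by translation invariance, does not depend on $y$. Kasteleyn's theorem on the torus~\cite{CR} says that $2Z_1$ is a signed sum of the Pfaffians of four matrices on $\mathcal T\setminus\{0\}$, each obeying the sign rule on every face. One of them, say $K$, has $|\Pf K|\ge Z_1/2$. After a gauge change it agrees with $\KK_{\{0\}}$ on $B_{\ell+1}$. For $y\in\partial B_\ell$, removing the monomers $0$ and $x$ by Lemma~\ref{lem:surgery}(i) gives
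\[
|K^{-1}(x,y)|\le\frac{2Z(\mathcal T\setminus\{0,x,y\})}{Z_1}\le C_x\frac{Z(\mathcal T\setminus\{y\})}{Z_1}=C_x,
\]
with $C_x$ independent of $\ell$. The function $K(\psi1_{B_\ell})$ is supported on $\partial B_\ell$. Applying $K^{-1}$ to it, we find
\[
|\psi(x)|\le CC_x\sum_{y\in\partial B_\ell}|\psi(y)|\le CC_x\Big(\ell\sum_{y\in\partial B_\ell}|\psi(y)|^2\Big)^{1/2}.
\]
Since $\psi\in\ell^2$, the right side tends to zero along a subsequence. This is a contradiction.

\emph{Sparse sets.} Let $b$ be a common lower bound for $\KK_\emptyset$ and $\KK_{\{0\}}$, and take $\ell_0>2r(b)+2$. A box of radius $r(b)+1$ contains at most one point of a sparse set $T$. On it, $\KK_T$ is gauge equivalent to a translate of one of these two operators. Lemma~\ref{lem:standard} completes the proof.
\end{proof}

\subsection{Removing an optimal set}
The next lemma shows that the correction can be made small in any domain by removing vertices from a single contour.

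\begin{lemma}\label{lem:optimal}
Let $n\ge40$ and $\theta\ge0$, and let $D$ fill $(B_{n+10},T_0)$. Let $S$ maximize $e^{-\theta|S|}Z(D\setminus S)$ among the subsets of $\Gamma=\{x:|x|=n+1\}$. Then
\begin{align}
|F_{D\setminus S}(x,y)|&\le Ce^{2\theta-\kappa(2n-|x|-|y|)}&&\text{for }x,y\in B_n\setminus T_0,\label{eq:opt1}\\
Z(D\setminus\{p,q\})&\le Ce^{2\theta}Z(D\setminus S)&&\text{for distinct }p,q\in\partial B_n.\label{eq:opt2}
\end{align}
\end{lemma}

\begin{proof}
Let $S_1\subset\Gamma$, and let $p,q\in\partial B_n\setminus S_1$ be distinct. Apply Lemma~\ref{lem:surgery}(i) at points of $\Gamma$ next to $p$ and to $q$. This gives a set $S_2\subset\Gamma$ with $|S_2|\le|S_1|+2$ and
\[
Z(D\setminus(S_1\cup\{p,q\}))\le CZ(D\setminus S_2)\le Ce^{\theta(|S_1|+2-|S|)}Z(D\setminus S).
\]
The choice $S_1=\emptyset$ gives~\eqref{eq:opt2}. The choice $S_1=S$ and~\eqref{eq:minor} give $|G_{D\setminus S}(p,q)|\le Ce^{2\theta}$, and then Lemma~\ref{lem:resolvent} gives~\eqref{eq:opt1}.
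\end{proof}

Sets that fill $(B_{n+10},T_0)$ exist by Lemma~\ref{lem:block}. Taking $\theta=0$, we obtain sets $D_n$ that fill $(B_n,T_0)$ and satisfy $F_{D_n}\to0$ pointwise. We call $(D_n)$ a \emph{reference sequence}.

\subsection{Proof of Proposition~\ref{prop:monomers}}
\begin{proof}
(i) Pair the points of $T$, and join faces adjacent to paired points by dual paths in $B_k$. Reversing the signs along these paths and deleting $T$ turns $K_D$ into $K_{D\setminus T}$. Let $\mathsf J$ be an antisymmetric matrix on $T$ with entries $\pm1$ on the pairs and zero elsewhere. Then
\[
K_{D\setminus T}\oplus\mathsf J=K_D+W,\qquad\KK_{T\cup T_0}\oplus\mathsf J=\KK_{T_0}+W,
\]
where $W$ is supported in $B_k$, does not depend on $D$, and has norm at most $C$. With all matrices indexed by $B_k\setminus T_0$,
\begin{align*}
\left(\frac{Z(D\setminus T)}{Z(D)}\right)^2&=\det(I+WG_D)\\
&=\det(I+W\GG_{T_0})\det\big(I+(I+W\GG_{T_0})^{-1}WF_D\big).
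\end{align*}
On $\ell^2$, the operator $I+W\GG_{T_0}=(\KK_{T\cup T_0}\oplus\mathsf J)\GG_{T_0}$ has an inverse of norm at most $C$, by Proposition~\ref{prop:invert}. It preserves the functions supported in $B_k$, so the same bound holds for the finite matrix. The trace norm of $F_D$ is at most $\|F_D\|_{B_k}$. This proves (i) with $\rho(T)=|\det(I+W\GG_{T_0})|^{1/2}>0$.

Along a reference sequence, $Z(D_n\setminus T)/Z(D_n)\to\rho(T)$. Thus $\rho(T)$ does not depend on the choices made, and it is translation invariant when $T_0=\emptyset$. The identity $(K_D+W)^{-1}=G_D(I+WG_D)^{-1}$ also shows that $G_{D_n\setminus T}\to\GG_{T\cup T_0}$ pointwise.

(ii) Call the sum $\sigma(e)$. Let $T'$ be obtained from $T$ by moving a point $u$ to its neighbor $u+e$, and suppose that $T'\cup T_0$ is also sparse. Let $d$ be the distance from $u$ to the rest of $T\cup T_0$. By~\eqref{eq:move} and Lemma~\ref{lem:resolvent},
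\[
\frac{\rho(T')}{\rho(T)}=\sum_{x\sim u}t(ux)|\GG_{T\cup T_0}(x,u+e)|=\sigma(e)+O(e^{-\kappa d}).
\]
Applying this also to the reverse move and letting $d\to\infty$ gives $\sigma(e)\sigma(-e)=1$. The symmetry $x\mapsto-x$ gives $\sigma(e)=\sigma(-e)$. Hence $\sigma(e)=1$, and the bounds for the move and its reverse yield
\begin{equation}\label{eq:step}
|\log\rho(T')-\log\rho(T)|\le Ce^{-\kappa d}.
\end{equation}

(iii) Take $N$ very large depending on $T$. Let $u$ be a point of $T$ of maximal norm. Move it outwards, in a coordinate direction realizing its norm, until $|u|=10N$. After $j$ steps it is at distance at least $\max(j,\ell_0)$ from the other points. Move a point $u'$ of maximal norm in the rest of $T$ in the same way, until $|u'|=N$. Then move $u$ to $u'+\ell_0e_2$ along a self-avoiding path that stays outside $B_{N/2}$ and at distance at least $\ell_0$ from $u'$. By~\eqref{eq:step}, all these moves together change $\log\rho$ by at most $C$. By Lemma~\ref{lem:surgery}(ii), so does the deletion of the two points. Now (iii) follows by induction on $|T|$.

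(iv) By~\eqref{eq:step}, the increments of $\log\rho(\{0,x\})$ in $x$ are $O(e^{-\kappa|x|})$. So it converges exponentially fast to a finite limit as $|x|\to\infty$.
\end{proof}

\section{Proof of Proposition~\ref{prop:couple}}\label{sec:couple}

\begin{proof}
Let $(D_n)$ be a reference sequence for $T_0=\emptyset$, and write $\GG=\GG_\emptyset$. By~\eqref{eq:local}, the measures $\PP_{D_n}$ converge to a Gibbs measure $\Psm$ of the stated form. We first note that for every finite set $X$,
\begin{equation}\label{eq:allmonomers}
\limsup_{n\to\infty}\frac{Z(D_n\setminus X)}{Z(D_n)}\le C^{|X|}.
\end{equation}
Indeed, if $X$ is not sparse, boundedly many applications of Lemma~\ref{lem:surgery}(i) decrease $|X|$. If $X$ is sparse and even, Proposition~\ref{prop:monomers}(iii) applies, and for odd $X$ the ratio is zero.

Let $\omega$ run over the sets of disjoint edges that cover $\Lambda$ and all meet $\Lambda$. By~\eqref{eq:local} and the expansion of the Pfaffian of a sum,
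\[
2d_\Lambda(\PP_D,\Psm)\le\sum_{I}|\Pf F_D[I]|\sum_{\omega:\,v(\omega)\supset I}t(\omega)\,|\Pf\GG[v(\omega)\setminus I]|,
\]
where $I$ runs over the nonempty even subsets of $\Lambda^+$.

Fix $I$ and the set $\omega_I$ of edges of $\omega$ meeting $I$, for which there are at most $6^{|I|}$ choices. Put $\omega'=\omega\setminus\omega_I$ and $X=v(\omega_I)\setminus I$, so that $|X|\le|I|$ and $v(\omega)\setminus I=X\cup v(\omega')$. By~\eqref{eq:minor},
\[
t(\omega')\,|\Pf\GG[v(\omega)\setminus I]|\le\liminf_{n\to\infty}\frac{t(\omega')Z(D_n\setminus(X\cup v(\omega')))}{Z(D_n)}.
\]
The numerator is the weight of the coverings of $D_n\setminus X$ that contain $\omega'$. Different $\omega'$ give disjoint sets of coverings, because $\omega'$ consists exactly of the dimers meeting $\Lambda\setminus v(\omega_I)$. By~\eqref{eq:allmonomers}, the inner sum above is therefore at most $C^{|I|}$. Finally, expanding each Pfaffian over pairings gives
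\[
\sum_{|I|=2j}|\Pf F_D[I]|\le\frac{\|F_D\|_{\Lambda^+}^j}{j!}.
\]
Summing over $j\ge1$ proves the proposition.
\end{proof}

\section{Proof of Proposition~\ref{prop:boundary}}\label{sec:boundary}

We now put back the set $S$ of Lemma~\ref{lem:optimal}. In $D\setminus S$ the correction is small beyond a depth of order $\theta$. There we can create a partner for each point of $S$ at bounded cost, and then annihilate each pair at cost $e^{C\theta}$. The total cost is subexponential in $n$ for a good choice of $\theta$.

\begin{lemma}\label{lem:subexp}
For every $\delta>0$ there is $n_0$ such that, if $n\ge n_0$ and $D$ fills $(B_{n+10},T_0)$, then $Z(D\setminus\{p,q\})\le e^{\delta n}Z(D)$ for all distinct $p,q\in\partial B_n$.
\end{lemma}

\begin{proof}
With $\Gamma$ as in Lemma~\ref{lem:optimal}, let
\[
\Phi(\theta)=\max_{S\subset\Gamma}\left(\log\frac{Z(D\setminus S)}{Z(D)}-\theta|S|\right),
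\]
and let $S_\theta$ be a maximizer. It is an even set. Pairing consecutive points along $\Gamma$ and using Lemma~\ref{lem:surgery}(iii), we see that $0\le\Phi\le C_1n$ for a constant $C_1$. Testing the maximum for $\theta/2$ with $S_\theta$ gives
\[
\Phi(\theta/2)-\Phi(\theta)\ge\tfrac12\theta|S_\theta|.
\]
Let $L$ be a large integer, and sum this over $\theta=2^{-j}n$ for $L\le j<2L$. For one of these values, $S=S_\theta$ satisfies
\begin{equation}\label{eq:pigeon}
\theta|S|\le\frac{2C_1n}{L},\qquad4^{-L}n\le\theta\le2^{-L}n.
\end{equation}
In particular, $|S|$ is bounded in terms of $L$. Below, $n$ is large depending on $L$, and the constants $C$ do not depend on $L$.

Put $\ell=\lceil2\theta/\kappa\rceil$, which is at most $n/4$ if $L$ is large. By~\eqref{eq:opt1},
\[
\|F_{D\setminus S}\|_{B_{n-\ell}}\le Cn^4e^{-2\theta},
\]
and the right side tends to zero as $n\to\infty$. For each point of $S$, choose a partner in $B_{n-\ell-1}\setminus B_{n/2}$ within distance $2\ell$ of it. Since $|S|$ is bounded and $\ell\to\infty$, the partners can be chosen distinct, forming a set $T$ with $T\cup T_0$ sparse. Apply Proposition~\ref{prop:monomers}(i),(iii) to $D\setminus S$, and then Lemma~\ref{lem:surgery}(iii) to $D$. This gives
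\[
Z(D\setminus S)\le C^{|S|}Z(D\setminus(S\cup T))\le e^{C\theta|S|}Z(D).
\]
Together with~\eqref{eq:opt2} and~\eqref{eq:pigeon}, we obtain
\[
Z(D\setminus\{p,q\})\le C\exp\big(2^{1-L}n+Cn/L\big)Z(D).
\]
The lemma follows by choosing $L$ large depending on $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
Apply Lemma~\ref{lem:subexp} with $\delta=\kappa/3$ and with $n-10$ in place of $n$. By~\eqref{eq:minor}, $|G_D(p,q)|\le e^{\kappa n/3}$ on $\partial B_{n-10}$. Lemma~\ref{lem:resolvent} then gives $|F_D(x,y)|\le Ce^{-\kappa n/3}$ for $x,y\in B_{2n/3}\setminus T_0$. Summing over $x$ and $y$ completes the proof.
\end{proof}

\appendix
\section{Proofs of Lemma~\ref{lem:standard} and Lemma~\ref{lem:resolvent}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:standard}]
(i) Choose functions $\chi_j$ with $\sum_j\chi_j^2=1$, supported in boxes of radius $r$ with bounded overlap, and with Lipschitz constant $C/r$. Commuting $\chi_j$ with $\KK_T$ gives
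\[
b\|\psi\|\le\Big(\sum_j\|\KK_T\chi_j\psi\|^2\Big)^{1/2}\le\|\KK_T\psi\|+\frac Cr\|\psi\|.
\]
Take $r\geq 2C/b$.

(ii) A bounded antisymmetric operator that is bounded below is invertible. Conjugating $\KK_T$ by the function $z\mapsto\exp(2\kappa\min(|z-y|,|x-y|))$ changes it by $O(\kappa)$ in norm. For small $\kappa$, the conjugated operator has an inverse of norm at most $2/b$. The $(x,y)$ entry of that inverse is $e^{2\kappa|x-y|}\GG_T(x,y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
Let $\psi_y=1_R\,\GG_T\delta_y$. Then $K_U\psi_y=\delta_y+\eta_y$, where $\eta_y$ is supported on $U\cap\partial R$. By Proposition~\ref{prop:invert}, both $\|\eta_y\|_1$ and $\max_{\partial R}|\psi_y|$ are at most $Ce^{-\kappa d_R(y)}$. We have $G_U\delta_y=\psi_y-G_U\eta_y$. Using this for $y$, then antisymmetry, and then the same identity for $x$, we get
\[
G_U(x,y)-\GG_T(x,y)=\langle G_U\delta_x,\eta_y\rangle=\langle\psi_x,\eta_y\rangle-\langle G_U\eta_x,\eta_y\rangle.
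\]
Both terms obey the stated bound.
\end{proof}

\end{document}
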